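# Anosov flows that are quasiconformal on one side

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to orbit equivalence, the possible forms of a transitive Anosov flow that is uniformly quasiconformal on an unstable bundle of dimension at least two. Nothing is assumed about the stable bundle. Transitivity need not be assumed if the unstable bundle has dimension two or carries a continuous invariant conformal structure. As a consequence, we remove volume preservation and the sphere-extension hypothesis from Fang's smooth classification, and transitivity from the classification of transversely holomorphic Anosov flows in dimension five.

## 1. Results

Let $\varphi_t$ be a $C^\infty$ Anosov flow on a closed connected manifold $M$, with generator $X$ and splitting $TM=E^s\oplus\mathbb RX\oplus E^u$. Put $n=\dim E^u$ and $m=\dim E^s$. The flow is **$u$-quasiconformal** if
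$$\kappa=\sup_{x,t}\ \|D\varphi_t|_{E^u_x}\|\,\|(D\varphi_t|_{E^u_x})^{-1}\|<\infty .$$
It is **quasiconformal** if the same also holds on $E^s$.

### Previous results

The following classifications of flows require quasiconformality on both bundles.

* Fang [F1, Theorem 1.2] proved that a transitive quasiconformal flow with $n,m\ge3$ is, up to finite covers, $C^\infty$ orbit equivalent to a toral suspension or a hyperbolic geodesic flow.
* For $\min(n,m)=2$, he assumed volume preservation and a sphere-extension property of the holonomies [F1, Theorem 1.3]. In [F2] he treated transversely symplectic flows.
* Abouanass [A] proved the same dichotomy for transitive transversely holomorphic Anosov flows on 5-manifolds.

Transitive quasiconformal Anosov diffeomorphisms with $n,m\geq2$ were classified by Kalinin–Sadovskaya [KS] and Zhang [Z1]. Under a one-sided hypothesis, these papers obtain global product structure. For holomorphic Anosov diffeomorphisms of complex codimension one, Zhang [Z2] recently removed transitivity from a theorem of Ghys [G1] and made the conjugacy holomorphic.

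### The models

Write $\mathbb H=\mathbb H^{n+1}$ and $S^n=\partial\mathbb H$. Let $G=\operatorname{Isom}(\mathbb H)$, the Möbius group of $S^n$. There are three kinds of model.

**(I)** The suspension of a hyperbolic affine automorphism of a closed flat manifold.

**(II)** The geodesic flow on $\Lambda\backslash T^1\mathbb H$, where $\Lambda<G$ is a cocompact lattice acting freely on $T^1\mathbb H$. Here $m=n$.

**(III)** A *Cannon–Thurston flow*. Here $m=1$, a cocompact lattice $\Lambda<G$ acts on $S^1$, and $\omega:S^1\to S^n$ is a continuous equivariant surjection. The flow on $\Lambda\backslash(S^1\times\mathbb H)$ moves $(\xi,p)$ by fixing $\xi$ and moving $p$ geodesically away from $\omega(\xi)$.

Up to finite covers, (I) and (II) are Fang's two models. Up to time reversal, (III) is the construction by which Fenley, Mann and Potrie disproved Verjovsky's conjecture [FMP].

The universal cover of each model has a natural map $D_0$ that is constant on weak stable leaves. In (I) it is the linear unstable coordinate. In (II) and (III) it is the forward endpoint of the geodesic.

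### New results

We say that **(H)** holds if at least one of the following does:

* **(H1)** $\varphi$ is transitive;
* **(H2)** $n=2$;
* **(H3)** $\varphi$ preserves a continuous conformal structure on $E^u$.

If $m=1$ and $n\ge2$, then (H1) is automatic by Verjovsky's theorem [V].

**Theorem A.** *Let $\varphi$ be $u$-quasiconformal with $n\ge2$, and assume (H). Then $\varphi$ is transitive, and there is a topological orbit equivalence $\Psi$ from $\varphi$ to a flow of type (I), (II) or (III). It can be chosen smooth transversally to the weak stable foliation: $D_0\circ\widetilde\Psi$ is a $C^\infty$ submersion.*

*In particular, if $m\notin\{1,n\}$, then $\varphi$ is orbit equivalent to a suspension of type (I).*

**Theorem B.** *Let $\varphi$ be quasiconformal with $n,m\ge2$, and assume that $\varphi$ or its time reversal satisfies (H). Then $\varphi$ is $C^\infty$ orbit equivalent to a flow of type (I) or (II).*

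*In particular, this holds for every quasiconformal Anosov flow with $\min(n,m)=2$, with no further hypothesis.*

**Corollary C.**

1. *Every transversely holomorphic Anosov flow on a closed connected 5-manifold is transitive and $C^\infty$ orbit equivalent to a flow of type (I) or (II).*
2. *A $u$-quasiconformal $C^\infty$ Anosov diffeomorphism of a closed connected manifold, with $n,m\ge2$ and satisfying (H), is topologically conjugate to an affine automorphism of a flat manifold.*

The equivalence in Theorem A cannot in general be made $C^1$; see §9. I do not settle whether (H) can be dropped when $n\ge3$ and $m\ge2$. I also do not determine which flows of type (III) have smooth quasiconformal representatives.

The proof rests on a counting estimate along stable leaves (§3). Its first use is to show that holonomies are Möbius. Its second is to control the points at infinity of unstable leaves, which replaces Fang's use of a second conformal structure.

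## 2. Euclidean structures on unstable leaves

We assume the hypotheses of Theorem A until the proof of Theorem B. The strong leaves $W^s,W^u$ are diffeomorphic to Euclidean spaces. The weak leaves are denoted $W^{cs},W^{cu}$. The Riemannian distance in $W^u$ is $d_u$, and $W^s_\varepsilon(x)$ is a Riemannian ball in $W^s(x)$.

A **holonomy map** always means a holonomy map of $W^{cs}$ between open subsets of strong unstable leaves. We use three kinds:

* the maps $\varphi_t$;
* for nearby $x,x'$, the short holonomy $\pi_{x,x'}$ from a ball in $W^u(x)$ to $W^u(x')$;
* for $y\in W^s(x)$, the germ $h_{x,y}$ at $x$ of the holonomy along a path from $x$ to $y$ in $W^s(x)$. It does not depend on the path.

Every holonomy germ at $x$ has the form $h_{\varphi_tx,y}\circ\varphi_t$.

**Lemma 2.1.** *Each strong unstable leaf has a homeomorphism onto $\mathbb R^n$, called a flat chart, such that all holonomy maps are smooth and conformal in these charts. Under (H1) or (H3), the charts are smooth and can locally be chosen to vary continuously with the base point in the $C^\infty$ topology.*

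*Proof.* Since $\kappa\|D\varphi_t|_{E^s}\|\to0$, the $C^1$ section theorem [HPS, Theorem 3.5], applied in $TM/\mathbb RX$, shows that $E^s\oplus\mathbb RX$ is $C^1$. So holonomy maps are $C^1$. In the identity
$$h_{x,y}=\varphi_{-t}\circ h_{\varphi_tx,\varphi_ty}\circ\varphi_t,$$
the derivative of the middle factor approaches the identity, in local trivializations, as $t\to+\infty$. Hence every holonomy map has distortion at most $\kappa^3$. For the same reason, holonomy maps preserve every continuous flow-invariant conformal structure on $E^u$.

*Cases (H1) and (H3).* Sadovskaya [S, Theorem 1.3] proved that a $u$-quasiconformal mixing Anosov flow, or transitive Anosov diffeomorphism, preserves a continuous conformal structure on $E^u$. A transitive Anosov flow that is not mixing is a constant-time suspension [F1, Lemma 2.1]. So (H1) implies (H3). Let $\tau$ be the invariant structure.

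We use the non-stationary linearization of [S], also recalled in [F1, §2.1], which does not require transitivity. It gives diffeomorphisms $\mathcal L_x:W^u(x)\to E^u_x$, continuous in $x$ in the $C^\infty$ topology, with
$$\mathcal L_x(x)=0,\qquad D_x\mathcal L_x=\mathrm{Id},\qquad \mathcal L_{\varphi_tx}\circ\varphi_t=D\varphi_t\circ\mathcal L_x .$$
The distance between the values of $(\mathcal L_x)_*\tau$ at $v$ and at $0$ equals the distance between the values of $(\mathcal L_{\varphi_{-t}x})_*\tau$ at $D\varphi_{-t}v$ and at $0$. The latter tends to zero. Thus $(\mathcal L_x)_*\tau$ is constant, and we obtain charts in which holonomies are $C^1$ and conformal. Such maps are smooth.

*Case (H2).* We use the circumcenter construction of Sullivan and Tukia [T]. The conformal structures on $E^u_x$ form a hyperbolic plane. Let $S_x$ be the set of pullbacks of the Riemannian conformal structure by all holonomy germs at $x$. These sets are uniformly bounded, and derivatives of holonomies carry them onto each other. Their circumcenters $\tau_x$ therefore form a bounded, holonomy-invariant conformal structure.

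This structure is Borel. Indeed, using only the germs $h_{\varphi_tx,y}\circ\varphi_t$ with $|t|\le k$ and $y\in W^s_k(\varphi_tx)$ gives continuous circumcenters, and these converge pointwise to $\tau$.

By the measurable Riemann mapping theorem, $\tau$ makes each unstable leaf a Riemann surface, and holonomies are holomorphic or antiholomorphic. Fix a closed disc in a leaf. Its image under $\varphi_{-t}$ is tiny for large $t$, and $\tau$ is bounded. So the disc is surrounded by annuli of arbitrarily large modulus. The leaf is therefore conformally $\mathbb C$ and not the unit disc. ∎

A conformal bijection of $\mathbb R^n$ is a similarity, so $\varphi_t$ is a similarity in flat charts.

**Lemma 2.2.** *For each $x\in M$ there is a metric $d_x$ on $W^u(x)$, a constant multiple of the Euclidean metric of the flat chart, with the following properties.*

1. *Given $R,\varepsilon>0$, for all sufficiently close $x,x'$ the map $\pi_{x,x'}$ is defined on the $d_x$-ball of radius $R$ about $x$ and is $e^\varepsilon$-bi-Lipschitz from $d_x$ to $d_{x'}$. Also, $d_x(x,y)$ is small if and only if $d_u(x,y)$ is small, uniformly in $x$.*
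2. *The map $\varphi_t$ is a similarity from $d_x$ to $d_{\varphi_tx}$ with ratio $e^{a(x,t)}$, where $a(x,t)=\int_0^t\alpha(\varphi_sx)\,ds$ and $\alpha>0$ is continuous.*

*Proof.* First normalize by $\max\{d_x(x,y):d_u(x,y)\le1\}=1$.

Let $x_k\to x$. The maps $\pi_{x,x_k}$ are defined and injective on balls with radii $R_k\to\infty$. Choose a flat chart on $W^u(x)$ that is isometric for $d_x$ and sends $x$ to $0$. Adjust the target charts by similarities so that $\pi_{x,x_k}$ fixes $0$ with derivative $\mathrm{Id}$.

These maps converge locally to the identity, with derivatives. For $n=2$ this is Koebe's distortion theorem. For $n\ge3$ they are, by Liouville's theorem, Möbius maps whose poles tend to infinity. The normalization now shows that the ratio of $d_{x_k}$ to the chart metric tends to $1$. Compactness of $M$ gives (1).

It follows that the logarithmic ratio $a_0(x,t)$ of $\varphi_t$ is a continuous cocycle tending uniformly to $+\infty$. Choose $T$ with $a_0(\cdot,T)>0$, and multiply $d_x$ by $\exp\bigl(\frac1T\int_0^Ta_0(x,s)\,ds\bigr)$. This preserves (1) and gives (2) with $\alpha=a_0(\cdot,T)/T$. ∎

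## 3. A counting estimate

Fix $\varepsilon_0>0$ so small that $\pi_{x,x'}$ is defined and injective on the unit $d_x$-ball about $x$ whenever $x'\in W^s_{\varepsilon_0}(x)$. For $0<r<1$, define $t=t_r(y)$ by $a(\varphi_{-t}y,t)=\log(1/r)$, and set
$$B_r(y)=\varphi_t\bigl(W^s_{\varepsilon_0}(\varphi_{-t}y)\bigr).$$
These are neighborhoods of $y$ in $W^s(y)$, and their diameters tend uniformly to zero with $r$. Conjugating the short holonomy by $\varphi_t$ gives:

> **(3.1)** If $y'\in B_r(y)$, then $h_{y,y'}$ extends to an injective holonomy map on the $d_y$-ball of radius $1/r$ about $y$.

A **small stable disc** is a closed ball $K$ in a strong stable leaf whose radius is well below the scale of local product structure. The next lemma is a variant of the Bowen–Ruelle volume lemma [BR].

**Lemma 3.1.** *A small stable disc $K$ is covered by at most $Cr^{-n}$ sets $B_r(y_i)$ with $y_i\in K$, where $C$ is independent of $r$.*

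*Proof.* For $y,y'\in K$, put $t=t_r(y)$, $t'=t_r(y')$, $x=\varphi_{-t}y$ and $x'=\varphi_{-t'}y'$. If $x,x'$ are close, put $w=\pi_{x',x}(x')\in W^u(x)$. We claim that for some $\eta>0$, independent of $r,y,y'$,
$$\operatorname{dist}(x,x')<\eta\ \text{ and }\ d_x(x,w)<\eta r\quad\Longrightarrow\quad y'\in B_r(y).\tag{3.2}$$

Below, $o(1)$ denotes a quantity tending uniformly to zero with $\eta$. Write $x'=\varphi_{s_0}w'$ with $s_0=o(1)$ and $w'\in W^s_{o(1)}(w)$. For $0\le s\le t$ we have $d_{\varphi_sx}(\varphi_sx,\varphi_sw)<\eta$. So the orbits of $x$ and $x'$ stay $o(1)$-close on $[0,t]$, and
$$\varphi_t\circ\pi_{x,x'}=\pi_{\varphi_tx,\varphi_tx'}\circ\varphi_t$$
near $x$. Lemma 2.2 gives
$$a(x',t)=a(x,t)+o(1)=a(x',t')+o(1).$$
Since $\min\alpha>0$, we get $t'-t=o(1)$.

Now $y'=\varphi_{t'-t+s_0}(\varphi_tw')$ is reached from $y$ by a short unstable move to $\varphi_tw$, a short stable move to $\varphi_tw'$, and a short move along the flow. But $y'$ lies in the local strong stable leaf of $y$. Uniqueness of local product coordinates forces $\varphi_tw=y$ and $t'-t+s_0=0$. Hence $w=x$ and $y'=\varphi_tw'\in B_r(y)$. This proves (3.2).

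Choose points $y_1,y_2,\dots\in K$ successively, with $y_j\notin B_r(y_i)$ for $i<j$, for as long as possible. Put $x_i=\varphi_{-t_r(y_i)}y_i$. Cover $M$ by finitely many sufficiently small sets $P$, independent of $r$, and fix a point $p$ in each.

For the indices with $x_i\in P$, the points $\pi_{x_i,p}(x_i)$ lie in the unit $d_p$-ball about $p$. By (3.2) and Lemma 2.2(1), they are $\eta r/2$-separated. There are therefore at most $C'r^{-n}$ of them. ∎

**Lemma 3.2.** *Let $K$ be a small stable disc, let $Z$ be $\mathbb R$ or $S^n$ with Lebesgue measure, and let $F:K\to Z$ be continuous. Suppose that for all $y\in K$ and all small $r$, the set $F(K\cap B_r(y))$ lies in a ball of measure at most $Cr^n$. Then $z\mapsto\#F^{-1}(z)$ is bounded by an integrable function. In particular, almost every fiber is finite.*

*Proof.* Take the cover of Lemma 3.1, and let $N_r(z)$ count the corresponding balls of $Z$ that contain $z$. Then $\int N_r$ is bounded independently of $r$. Since the diameters of the covering sets tend to zero,
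$$\#F^{-1}(z)\le\liminf_{k\to\infty}N_{1/k}(z).$$
Apply Fatou's lemma. ∎

## 4. Holonomies are Möbius

**Proposition 4.1.** *In flat charts, every holonomy map is locally Möbius.*

*Proof.* For $n\ge3$ this is Liouville's theorem. Let $n=2$. Following Ghys [G1] and Zhang [Z1], we use the Schwarzian derivative. Lemma 3.2 replaces their argument based on transitivity.

Let $Q_x$ be the Euclidean plane of real parts of quadratic differentials at $x\in W^u(x)$. Holonomy germs induce similarities between these planes. For $y\in W^s(x)$, let $\sigma(x,y)\in Q_x$ be the real part of the Schwarzian of $h_{x,y}$ at $x$, computed in flat charts oriented so that $h_{x,y}$ is holomorphic. It is independent of these choices. By Lemma 2.2(1), it is continuous in $(x,y)$ at bounded stable distance. The chain rule gives
$$\sigma(x,y')=\sigma(x,y)+h_{x,y}^*\sigma(y,y'),\qquad \sigma(x,y)=\varphi_t^*\sigma(\varphi_tx,\varphi_ty).\tag{4.1}$$
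It suffices to prove $\sigma\equiv0$, since then every holonomy map has zero Schwarzian at every point.

Let $K$ be a small stable disc about $x$, and put $F=\sigma(x,\cdot)|_K$. The Kraus–Nehari inequality bounds by $6r^2$ the Schwarzian, at the center, of a univalent function on a disc of radius $1/r$. So (3.1) and (4.1) give
$$|F(y')-F(y)|\le Cr^2\qquad (y\in K,\ y'\in K\cap B_r(y)).$$
Thus Lemma 3.2 applies to both real coordinates of $F$.

*Case $m\ge2$.* A finite set cannot disconnect $K$. So a continuous real function on $K$ with almost all level sets finite is constant. Hence $F\equiv F(x)=0$, and (4.1) gives $\sigma\equiv0$.

*Case $m=1$.* By Banach's indicatrix theorem, $F$ has bounded variation. Let $V_x\subset Q_x$ be the real span of $\sigma(x,W^s(x))$. By (4.1), $V$ is invariant under all holonomies. Its dimension is lower semicontinuous. Weak stable leaves are dense, because $\varphi$ is transitive when $m=1$. So $\dim V$ is constant and $V$ is continuous.

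Suppose $\dim V=1$. In a flat chart, the angle between the lines $V_y$ and $V_{y'}$ at two points of one unstable leaf is unchanged by the similarities $\varphi_{-t}$. By continuity it tends to zero as $t\to\infty$. So $V$ is constant in flat charts. Any holomorphic holonomy $h$ then has $(h')^2$ of locally constant argument, so it is locally affine. This gives $V=0$, a contradiction.

Suppose $\dim V=2$. The *width* of a planar set is the least width of a strip containing it. By compactness, there are $R,c>0$ such that every set $\sigma(w,W^s_R(w))$ has positive diameter and width at least $c$ times that diameter. For $y\in\operatorname{int}K$, the arcs $I_t=\varphi_tW^s_R(\varphi_{-t}y)$ shrink to $y$. By (4.1), for large $t$,
$$\operatorname{width}F(I_t)\ge c\operatorname{diam}F(I_t)>0.$$
On the other hand, $F$ is a nonconstant rectifiable curve. Choose $y$ corresponding to an interior point where its arclength parametrization has a derivative of norm one. At such a point the ratio of width to diameter tends to zero, a contradiction.

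Hence $V=0$. ∎

## 5. A global product decomposition

From now on we work in $\widetilde M$, with deck group $\Gamma$. Proposition 4.1 gives $W^{cs}$ a transverse Möbius structure. Analytic continuation yields a homomorphism $\rho:\Gamma\to G$ and a continuous equivariant developing map
$$D:\widetilde M\to S^n.$$
It is constant on weak stable leaves and locally Möbius on strong unstable leaves.

Choose an isometry $u_x:\mathbb R^n\to(W^u(x),d_x)$ with $u_x(0)=x$. Since $\mathbb R^n$ is connected, $D\circ u_x$ is the restriction of a single element $g_x\in G$. Therefore
$$D:W^u(x)\to S^n\setminus\{\omega(x)\}\ \text{ is a homeomorphism, where }\ \omega(x)=g_x(\infty).\tag{5.1}$$
In particular, $\omega$ is constant on weak unstable leaves.

Use the upper half-space model of $\mathbb H$, with base point $o=(0,1)$ and downward unit vector $v_0$ at $o$. Put
$$\Phi(x)=g_xv_0\in T^1\mathbb H,\qquad p(x)=g_xo\in\mathbb H.$$
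These do not depend on the choice of $u_x$. They are equivariant, and they are continuous by Lemma 2.2(1). The geodesic of $\Phi(x)$ runs from $\omega(x)$ to $D(x)$. If $\psi$ denotes the geodesic flow, Lemma 2.2(2) gives
$$\Phi(\varphi_tx)=\psi_{a(x,t)}\Phi(x).\tag{5.2}$$

So $\widetilde M$ has no closed orbit. It follows that **an orbit meets a strong stable leaf at most once**. Otherwise some $\varphi_t$ with $t>0$ would preserve and contract that leaf, and would have a fixed point.

Let $q:\widetilde M\to L$ be the quotient map to the space of weak unstable leaves. We regard $\omega$ as a continuous map $L\to S^n$.

**Proposition 5.1.**

1. *$L$ is a connected Hausdorff $m$-manifold, and $(q,p):\widetilde M\to L\times\mathbb H$ is an equivariant homeomorphism.*
2. *For every $z\in S^n$, the map $q$ induces a bijection between the weak stable leaves in $D^{-1}(z)$ and the components of $L\setminus\omega^{-1}(z)$. Each component is homeomorphic to $\mathbb R^m$.*
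3. *For almost every $z$, the set $\omega^{-1}(z)$ is closed and discrete in $L$.*

*Proof.* By (5.1), a leaf $\ell\in L$ contains exactly one orbit with $D=z$ if $z\ne\omega(\ell)$, and none if $z=\omega(\ell)$. Hence $q$ is injective on each strong stable leaf. It is also open there, by local product structure. This gives charts $q(W^s(x))\cong\mathbb R^m$.

For the same reason, the charts coming from distinct weak stable leaves in $D^{-1}(z)$ are disjoint, and their union is $L\setminus\omega^{-1}(z)$. This proves (2).

Given $\ell\ne\ell'$, choose $z\notin\{\omega(\ell),\omega(\ell')\}$. The two points then lie in one chart or in two disjoint charts. So $L$ is Hausdorff.

The geodesics issuing from $\omega(\ell)$ foliate $\mathbb H$. By (5.1) and (5.2), $p$ maps the leaf $\ell$ bijectively onto $\mathbb H$. So $(q,p)$ is a continuous bijection between manifolds of equal dimension. Invariance of domain gives (1).

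Finally, let $K$ be a small stable disc, $y\in K$ and $y'\in B_r(y)$. By (3.1), $D(W^u(y'))$ contains $g_y(\{|v|<1/r\})$. Hence
$$\omega(y')\in g_y\bigl(\{|v|\ge1/r\}\cup\{\infty\}\bigr).$$
The elements $g_y$, $y\in K$, lie in a compact subset of $G$. So this set is a spherical ball of measure at most $Cr^n$. By Lemma 3.2, almost every fiber of $\omega|_K$ is finite. Countably many sets $q(\operatorname{int}K)$ cover $L$, which proves (3). ∎

Call $z$ **generic** if $\omega^{-1}(z)$ is closed and discrete. If $m\ge2$, such a set cannot disconnect $L$. Thus:

> **(5.3)** If $m\ge2$ and $z$ is generic, then $D^{-1}(z)$ is a single weak stable leaf, and $L\setminus\omega^{-1}(z)\cong\mathbb R^m$.

We identify $\widetilde M$ with $L\times\mathbb H$. If $m=1$, then $L\cong\mathbb R$, since $\widetilde M$ is simply connected.

## 6. The holonomy group

We exclude dense holonomy using the principle, due to Carrière–Ghys [CG] and Zimmer [Zi], that dense subgroups of simple Lie groups do not act amenably on them by translations. We give a direct argument. Let $\operatorname{Prob}(\Gamma)$ carry the $\ell^1$ distance and the left action of $\Gamma$.

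**Lemma 6.1.** *For $T>0$ there are maps $\lambda_T:L\times G\to\operatorname{Prob}(\Gamma)$, continuous in $g\in G$, such that*

1. *$\lambda_T(\gamma\ell,\rho(\gamma)g)=\gamma\lambda_T(\ell,g)$;*
2. *for all $\ell,\ell'$ and almost every $g$, $\ \|\lambda_T(\ell,g)-\lambda_T(\ell',g)\|_1\to0$ as $T\to\infty$.*

*Proof.* Choose a compactly supported continuous function $\beta\ge0$ on $\widetilde M$ with $\sum_\gamma\beta(\gamma^{-1}x)=1$. The formula $\theta(x)(\gamma)=\beta(\gamma^{-1}x)$ defines an equivariant, uniformly continuous map $\theta:\widetilde M\to\operatorname{Prob}(\Gamma)$.

*Case $m\ge2$.* Put $o_T=(0,e^{-T})\in\mathbb H$ and $\lambda_T(\ell,g)=\theta(\ell,go_T)$. Property (1) is clear.

For almost every $g$, the point $z=g(0)$ is generic and differs from $\omega(\ell)$ and $\omega(\ell')$. By (5.3), there are $x\in\ell$ and $x'\in\ell'$ on one strong stable leaf, with $D(x)=z$. Thus $\operatorname{dist}(\varphi_tx,\varphi_tx')\to0$.

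The rays $go_T$ and $p(\varphi_tx)$ both end at $z$. So there is $t(T)\to\infty$ such that the distance from $go_T$ to $p(\varphi_{t(T)}x)$ tends to zero. The same holds for $x'$, because $p$ is uniformly continuous.

By equivariance and cocompactness, the maps $\mathbb H\to\widetilde M$, $v\mapsto(\ell,v)$, are uniformly continuous. Hence $(\ell,go_T)$ approaches $\varphi_{t(T)}x$, and $(\ell',go_T)$ approaches $\varphi_{t(T)}x'$. Property (2) follows.

*Case $m=1$.* Let $\nu$ be Lebesgue measure on $L\cong\mathbb R$. For $v\in\mathbb H$, define
$$d\nu_v(\ell)=\sum_\gamma\theta(\ell,v)(\gamma)\,d(\gamma_*\nu)(\ell).$$
These measures are locally finite, nonatomic and of full support. They vary continuously with $v$, and $\gamma_*\nu_v=\nu_{\rho(\gamma)v}$.

By cocompactness, there is $c>0$ such that, for every $(\ell,v)$, both half-lines starting at $\ell$ have $\nu_v$-mass at least $c$. Since $\ell$ is arbitrary, every half-line has infinite mass.

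Let $\lambda_T(\ell,g)$ be the $\nu_{go}$-average of $\theta(\cdot,go)$ over the interval having mass $T$ on each side of $\ell$. Then (1) holds, and the norm in (2) is at most $\nu_{go}([\ell,\ell'])/T$. ∎

**Proposition 6.2.** *Either $\rho(\Gamma)$ fixes a point of $S^n$, or it is a cocompact lattice in $G$.*

*Proof.* Let $H=\overline{\rho(\Gamma)}$, with Lie algebra $\mathfrak h\subset\mathfrak g$. Since $p$ is onto, $H$ acts cocompactly on $\mathbb H$. Assume that $H$ fixes no point of $S^n$. We must show $\mathfrak h=0$.

*Suppose $0\ne\mathfrak h\ne\mathfrak g$.* The normalizer $N$ of $\mathfrak h$ contains $H$ and, being algebraic, has finitely many components. So $N^0$ acts cocompactly on $\mathbb H$. Also $N^0\neq G^0$, because $\mathfrak g$ is simple.

Every proper connected Lie subgroup of $SO_0(n+1,1)$ acts reducibly on $\mathbb R^{n+1,1}$ [DO]. So $N^0$ fixes a point of $S^n$ or preserves a proper totally geodesic subspace of $\mathbb H$, possibly a point. Cocompactness excludes the second option. It also makes the fixed point unique, since two would give an invariant geodesic. This point is then fixed by $N\supset H$, a contradiction.

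*Suppose $\mathfrak h=\mathfrak g$.* Every dense subgroup of a connected semisimple real Lie group contains a dense free subgroup [BG]. Apply this to $\rho(\Gamma)\cap G^0$, and take two noncommuting elements of the free subgroup. We obtain $s_1,s_2\in\Gamma$ that freely generate a subgroup $\mathbb F$, with $\rho(s_1),\rho(s_2)$ as close to the identity as we wish.

Fix a continuous compactly supported probability density $\zeta$ on $G$, and choose the $s_i$ so that $\|\zeta(\rho(s_i)^{-1}\cdot)-\zeta\|_{L^1}<1/5$. Fix $\ell\in L$ and put $\mu_T=\int\zeta(g)\lambda_T(\ell,g)\,dg$. By Lemma 6.1(1),
$$s_i\mu_T=\int\zeta(\rho(s_i)^{-1}g)\,\lambda_T(s_i\ell,g)\,dg .$$
By Lemma 6.1(2) and dominated convergence, $\mu=\mu_T$ satisfies $\|s_i^{\pm1}\mu-\mu\|_1<1/5$ for large $T$.

Write $\Gamma=\mathbb F\Sigma$, where $\Sigma$ is a set of coset representatives. Let $Y_1$ consist of the elements whose $\mathbb F$-part is a reduced word beginning with $s_1^{\pm1}$, and let $Y_2=\Gamma\setminus Y_1$. The sets $Y_1,\ s_2Y_1,\ s_2^{-1}Y_1$ are disjoint, and so are $Y_2,\ s_1Y_2,\ s_1^{-1}Y_2$. Hence $3\mu(Y_j)\le1+2/5$ for $j=1,2$. This contradicts $\mu(Y_1)+\mu(Y_2)=1$. ∎

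## 7. The lattice case

Assume that $\Lambda=\rho(\Gamma)$ is a cocompact lattice. Since $\Gamma$ acts freely, properly and cocompactly on $L\times\mathbb H$, and $\Lambda$ is discrete, $\ker\rho$ acts freely, properly and cocompactly on $L$. So $\omega(L)$ is compact and $\Lambda$-invariant. The action of $\Lambda$ on $S^n$ is minimal, so $\omega$ is onto.

If $m=1$, then $L/\ker\rho$ is a circle and $M\cong\Lambda\backslash(S^1\times\mathbb H)$. By (5.2), this homeomorphism is an orbit equivalence with a flow of type (III).

Now let $m\ge2$. We show that $\Phi$ is a homeomorphism.

**Step 1: $L\cong S^m$.** Take a generic $z$ and a point $\ell\in\omega^{-1}(z)$. Let $B$ be a closed coordinate ball about $\ell$ containing no other point of this fiber. By (5.3), $U=L\setminus\omega^{-1}(z)$ is homeomorphic to $\mathbb R^m$, so it has one end.

The set $\operatorname{int}B\setminus\{\ell\}$ is a component of $U\setminus\partial B$ that is not relatively compact in $U$. Therefore $U\setminus\operatorname{int}B$ is compact. It follows that $U\cup\{\ell\}$ is compact. It is also dense in $L$. So $L$ is the one-point compactification of $\mathbb R^m$.

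**Step 2: every fiber of $\omega$ is connected.** For any $z$, the components of $L\setminus\omega^{-1}(z)$ are contractible. Since $m-1\ge1$, we have $H_{m-1}(L\setminus\omega^{-1}(z))=0$. By Alexander duality, the reduced Čech cohomology of $\omega^{-1}(z)$ vanishes in degree zero.

**Step 3: $\Phi$ is injective.** Let $v\in T^1\mathbb H$ have base point $\bar v$ and endpoints $v^\pm$. Then
$$\Phi^{-1}(v)=\omega^{-1}(v^-)\times\{\bar v\}$$
is a nonempty connected subset of $D^{-1}(v^+)$.

By compactness of $L$ and cocompactness of $\Lambda$, the set $L\times\{\bar v\}$ is covered by a uniformly bounded number of small open product boxes. Each box meets $D^{-1}(v^+)$ in at most one plaque. So $\Phi^{-1}(v)$ lies in one weak stable leaf and has uniformly bounded intrinsic diameter there. Consequently there is $R$ such that, whenever $\Phi(x)=\Phi(y)$, the orbit of $y$ meets $W^s_R(x)$.

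Suppose $\Phi(x)=\Phi(y)$. By (5.2), for every $t>0$ some point on the orbit of $y$ has the same image as $\varphi_{-t}x$. So this orbit meets $\varphi_tW^s_R(\varphi_{-t}x)$. These sets shrink to $x$, and the orbit meets $W^s(x)$ only once. Hence it contains $x$. By (5.2), $\Phi$ is injective on orbits, so $x=y$.

Thus $\Phi$ is a continuous bijection. It is proper because $L$ is compact, so it is a homeomorphism. Therefore $m=n$, the representation $\rho$ is injective, and $\Lambda$ acts freely on $T^1\mathbb H$. By (5.2), $\Phi$ descends to an orbit equivalence with a flow of type (II).

## 8. The fixed-point case

Assume that $\rho(\Gamma)$ fixes a point. After composing $D$ with an element of $G$, this point is $\infty$, and $\rho(\Gamma)$ consists of similarities of $\mathbb R^n$.

**Step 1: $\omega\equiv\infty$.** The set $D^{-1}(\infty)$ is closed and $\Gamma$-invariant, and it meets each small product box in at most one plaque. If it were nonempty, its projection to $M$ would contain a compact weak stable leaf. This is impossible, since $\varphi_t$ would be a diffeomorphism of that leaf with Jacobian less than $1$ for large $t$.

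So $\omega\equiv\infty$ by (5.1). By Proposition 5.1(2), each $D^{-1}(z)$ with $z\in\mathbb R^n$ is a single weak stable leaf. It meets every weak unstable leaf in exactly one orbit.

**Step 2: a cross-section.** Write $p(x)=(D(x),e^{-b(x)})$, and let $e^{-\chi(\gamma)}$ be the ratio of $\rho(\gamma)$. Then
$$b(\varphi_tx)=b(x)+a(x,t),\qquad b(\gamma x)=b(x)+\chi(\gamma).$$

Suppose that $\gamma\ne1$ and that $\rho(\gamma)$ fixes some $z\in\mathbb R^n$. Then $\gamma$ preserves the leaf $D^{-1}(z)$, so $\gamma W^s(x)=\varphi_tW^s(x)$ for some $x$ and $t$. Strong stable leaves in $M$ are simply connected, so $t\ne0$. The contraction principle, applied to an iterate of $\gamma^{-1}\varphi_t$ or of its inverse, gives a point $y$ with $\gamma y=\varphi_ty$. Hence
$$|\chi(\gamma)|=|a(y,t)|\ge t_0\min\alpha,$$
where $t_0>0$ is the least period of $\varphi$.

It follows that $\rho$ is injective. Every similarity of ratio different from $1$ has a fixed point, so $\chi(\Gamma)$ is discrete. It is nonzero because $b$ is unbounded. Write $\chi(\Gamma)=c\mathbb Z$ with $c>0$. Put $\Gamma_0=\ker\chi$, and choose $\gamma_0$ with $\chi(\gamma_0)=-c$.

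Choose a smooth function $b_1$ with the same equivariance as $b$ and with $|b_1-b|<\frac12\min\alpha$. Then $b_2=\int_0^1b_1\circ\varphi_s\,ds$ satisfies $Xb_2>0$. The hypersurface $\widetilde N=\{b_2=0\}$ meets each orbit once, so it is connected and simply connected. Its quotient $N=\Gamma_0\backslash\widetilde N$ is a closed cross-section, with an Anosov return map $f$.

Identify $\widetilde N$ with the orbit space. Then $\gamma_0$ acts as a lift $\tilde f$ of $f$, and $\tilde f$ has a fixed point by the argument above. We have $D\circ\tilde f=\rho(\gamma_0)\circ D$, where $\rho(\gamma_0)$ has ratio $e^c>1$.

**Step 3: polynomial global product structure.** By Step 1, $(q,D):\widetilde N\to L\times\mathbb R^n$ is a continuous bijection, hence a homeomorphism. The fibers of $q$ and $D$ are the unstable and stable leaves of $\tilde f$. In this step, $d,d_u,d_s$ denote distances in $\widetilde N$ and in these leaves.

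Let $x^z$ be the point of the unstable leaf of $x$ with $D=z$. The group $\Gamma_0$ acts cocompactly on $\widetilde N$ and isometrically on $\mathbb R^n$. So $D$ is uniformly continuous, and $(x,z)\mapsto x^z$ is uniformly continuous on $\{|D(x)-z|\le1\}$. Moreover, each leaf meets a small product box in at most one plaque. Subdividing paths therefore gives:

* (i) $|D(x)-D(y)|\le C(1+d(x,y))$;
* (ii) $d_u(x,x^z)\le C(1+|D(x)-z|)$;
* (iii) if a path of length $l$ from $x$ to $y$ has its $D$-image within distance $1$ of $z$, then $d_s(x^z,y^z)\le C(1+l)$.

Given $x,y$, put $z=D(y)$ and $R=2+d(x,y)$. The point $[x,y]=x^z$ is the intersection of the unstable leaf of $x$ with the stable leaf of $y$. By (i) and (ii), $d_u(x,[x,y])\le C'R$.

Join $x$ to $y$ by a minimizing geodesic. By (i), its $D$-image lies within $CR$ of $z$. Apply $\tilde f^{-k}$, where $e^{ck}\ge CR$ and $k=O(\log R)$. The new path has length polynomial in $R$, and its $D$-image lies within distance $1$ of $D(\tilde f^{-k}y)$. Apply (iii), and then $\tilde f^k$, which is uniformly Lipschitz on stable leaves. We conclude that
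$$d_u(x,[x,y])+d_s(y,[x,y])$$
is bounded by a polynomial in $d(x,y)$.

Hammerlindl [H, Theorem 1.1] proved that an Anosov diffeomorphism with global product structure and such a polynomial bound is topologically conjugate to a hyperbolic affine automorphism of an infranilmanifold.

We may therefore identify $\widetilde N$ topologically with a simply connected nilpotent Lie group $\mathcal N$ on which $\Gamma$ acts affinely. The left translations in $\Gamma_0$ form a lattice $\Delta$, which has finite index in $\Gamma_0$ and is normal in $\Gamma$. Taking the fixed point of $\tilde f$ as origin, $\gamma_0$ acts by a hyperbolic automorphism $A$.

**Step 4: the model is flat.**

**Lemma 8.1.** *Let $\rho'$ be a homomorphism from $\Gamma$ to the similarities of $\mathbb R^k$.*

1. *A finite-index subgroup of $\Delta$ is mapped to translations.*
2. *If $\mathcal N$ is abelian and $\rho'(\gamma_0)$ is not an isometry, then every continuous $\rho'$-equivariant map $D':\mathcal N\to\mathbb R^k$ is affine.*

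*Proof.* Let $\Delta'\subset\Delta$ be $A$-invariant and of finite index. Then $H_1(\Delta';\mathbb R)$ is the abelianization of the Lie algebra of $\mathcal N$, on which $A$ is hyperbolic. So any homomorphism from $\Delta'$ to an abelian group that is invariant under a nonzero power of $A$ has finite image.

Apply this first to the similarity ratio. It shows that $\rho'(\Delta)$ consists of isometries. The closure of their linear parts is a compact nilpotent Lie group, so its identity component is a torus. Let $\Delta'$ be the preimage of that torus. Over $\mathbb C$, the linear representation of $\Delta'$ is a sum of finitely many characters, and $A$ permutes them. Each therefore has finite image. This proves (1).

For (2), take $D'(0)$ as origin, so that $B=\rho'(\gamma_0)$ is linear. The translation homomorphism from (1) extends to a linear map $P:\mathcal N\to\mathbb R^k$ with $PA=BP$. The map $D'-P$ is periodic, hence bounded. Its image is invariant under $B^{\pm1}$, and one of these two maps is expanding. So $D'=P$. ∎

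Apply the lemma to the injective homomorphism $\rho$. Part (1) shows that $\Delta$ is virtually abelian, so $\mathcal N=\mathbb R^{n+m}$. Thus $\varphi$ is orbit equivalent to a flow of type (I). Part (2) shows that $D$ is affine in the model coordinates. Its fibers are the stable leaves, so it is the unstable coordinate $D_0$, up to an affine isomorphism.

## 9. Conclusion of the proofs

### Proof of Theorem A

Sections 6–8 give an orbit equivalence $\Psi$ with one of the models, such that $D=D_0\circ\widetilde\Psi$. Models (I) and (II) are transitive, and case (III) is covered by [V]. So $\varphi$ is transitive.

We may now repeat the construction with the smooth flat charts that Lemma 2.1 provides under (H1). Then $D$ is constant on weak stable leaves. It is smooth along strong unstable leaves, with all leafwise derivatives continuous on $\widetilde M$.

Journé's lemma [J] states that a function which is uniformly $C^\infty$ along two complementary continuous foliations with uniformly smooth leaves is $C^\infty$. So $D$ is smooth. It is a submersion because its restriction to each $W^u$ is a local diffeomorphism. ∎

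### Proof of Theorem B

By Theorem A, applied to $\varphi$ or its reversal, the flow is transitive. So our construction applies to both. It gives smooth submersions
$$D:\widetilde M\to S^n,\qquad D^-:\widetilde M\to S^m,$$
with holonomy representations $\rho$ and $\rho^-$. The pair $(D^-,D)$ is a submersion whose derivative has kernel $\mathbb RX$.

Case (III) does not occur, since $n,m\ge2$. The group $\Gamma$ is virtually solvable in case (I) and is not in case (II). So $\varphi$ and its reversal fall in the same case.

In case (I), Lemma 8.1(2) shows that both $D$ and $D^-$ are affine in the coordinates $\mathbb R^{n+m}$ on the model orbit space. Together they form an affine coordinate system.

In case (II), $m=n$, and $\rho,\rho^-$ are isomorphisms onto cocompact lattices of $G$. By Mostow rigidity, we may assume $\rho^-=\rho$. Both $D^-$ and $\omega$ then induce equivariant homeomorphisms $L\to S^n$. A homeomorphism of $S^n$ commuting with a cocompact lattice fixes the dense set of attracting fixed points, so it is the identity. Hence $D^-=\omega$, and $(D^-,D)$ gives the two endpoints of the model geodesic.

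In both cases, $\widetilde\Psi$ induces a diffeomorphism between the lifted orbit spaces. It remains to adjust $\Psi$ along orbits, which we do by the averaging argument of Ghys [G2]. Let $(M_0,\psi)$ denote the model.

The pairs $(x,y)\in\widetilde M\times\widetilde M_0$ with $y$ on the orbit of $\widetilde\Psi(x)$ form a smooth principal $\mathbb R$-bundle over $\widetilde M$. Its quotient over $M$ has a smooth section. This gives a smooth equivariant map $\Psi_1$ that differs from $\widetilde\Psi$ by a bounded displacement along orbits.

Write $\Psi_1(\varphi_tx)=\psi_{u(x,t)}\Psi_1(x)$. Then $u$ is a smooth cocycle on $M$, and $u(\cdot,T)>0$ for large $T$. Set
$$\Psi_2(x)=\psi_{\bar u(x)}\Psi_1(x),\qquad \bar u(x)=\frac1T\int_0^Tu(x,s)\,ds .$$
The derivative of $\Psi_2$ sends $X$ to $u(x,T)/T$ times the generator of $\psi$. This factor is bounded below by a positive constant. Since $\Psi_2$ also induces a diffeomorphism of orbit spaces, it is an equivariant diffeomorphism. It descends to the required orbit equivalence. ∎

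### Proof of Corollary C

(1) The transverse complex structure on $TM/\mathbb RX$ is continuous and flow-invariant. It therefore preserves the stable and unstable subbundles, which are characterized by forward and backward decay. So $n=m=2$, and the flow is conformal on both. Apply Theorems A and B.

(2) Apply Theorem A to the suspension. Its fundamental group has a homomorphism to $\mathbb Z$ that is positive on every periodic orbit. This excludes (II), where a closed geodesic and its reverse represent inverse conjugacy classes.

We are therefore in the situation of §8. Hyperbolicity of $A$ implies that $\operatorname{Hom}(\Gamma,\mathbb R)$ is one-dimensional. So $\Gamma_0$ is the fundamental group of the original manifold, and $\gamma_0$ acts on the orbit space as a lift of the original diffeomorphism. That diffeomorphism is thus conjugate to $f$, and hence to the affine model. ∎

### The equivalence in Theorem A need not be $C^1$

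Let $X$ generate the geodesic flow of a closed hyperbolic manifold of dimension at least three. Choose a smooth, $C^1$-small vector field $Z$ that is tangent to the weak stable foliation, vanishes on a given periodic orbit, and changes the stable Jacobian of that orbit.

The flow of $X+Z$ is Anosov and has the same weak stable foliation. This foliation is transversely conformal, so the new flow satisfies (H3) and is $u$-quasiconformal.

The unstable Jacobian of the chosen orbit is determined by the holonomy of this foliation, so it is unchanged. The Poincaré map of the orbit therefore has determinant different from $\pm1$. Since all flows of types (I) and (II) preserve volume, the new flow is not $C^1$ orbit equivalent to any of them.

## References

[A] M. Abouanass, *On global rigidity of transversely holomorphic Anosov flows*, arXiv:2505.06572.

[BG] E. Breuillard and T. Gelander, *On dense free subgroups of Lie groups*, J. Algebra 261 (2003).

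[BR] R. Bowen and D. Ruelle, *The ergodic theory of Axiom A flows*, Invent. Math. 29 (1975).

[CG] Y. Carrière and É. Ghys, *Relations d'équivalence moyennables sur les groupes de Lie*, C. R. Acad. Sci. Paris 300 (1985).

[DO] A. J. Di Scala and C. Olmos, *The geometry of homogeneous submanifolds of hyperbolic space*, Math. Z. 237 (2001).

[F1] Y. Fang, *On orbit equivalence of quasiconformal Anosov flows*, arXiv:math/0503192.

[F2] Y. Fang, *On the rigidity of quasiconformal Anosov flows*, Ergodic Theory Dynam. Systems 27 (2007).

[FMP] S. Fenley, K. Mann and R. Potrie, *Exotic codimension one Anosov flows*, arXiv:2605.25082.

[G1] É. Ghys, *Holomorphic Anosov systems*, Invent. Math. 119 (1995).

[G2] É. Ghys, *Déformations de flots d'Anosov et de groupes fuchsiens*, Ann. Inst. Fourier 42 (1992).

[H] A. Hammerlindl, *Polynomial global product structure*, Proc. Amer. Math. Soc. 142 (2014); arXiv:1203.5319.

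[HPS] M. Hirsch, C. Pugh and M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.

[J] J.-L. Journé, *A regularity lemma for functions of several variables*, Rev. Mat. Iberoamericana 4 (1988).

[KS] B. Kalinin and V. Sadovskaya, *On local and global rigidity of quasiconformal Anosov diffeomorphisms*, J. Inst. Math. Jussieu 2 (2003).

[S] V. Sadovskaya, *On uniformly quasiconformal Anosov systems*, Math. Res. Lett. 12 (2005).

[T] P. Tukia, *On quasiconformal groups*, J. Analyse Math. 46 (1986).

[V] A. Verjovsky, *Codimension one Anosov flows*, Bol. Soc. Mat. Mexicana 19 (1974).

[Z1] J. Zhang, *On the global product structure for uniformly quasiconformal Anosov diffeomorphisms*, arXiv:2311.00251.

[Z2] J. Zhang, *Codimension-one holomorphic Anosov diffeomorphisms*, arXiv:2609.37695.

[Zi] R. Zimmer, *Amenable actions and dense subgroups of Lie groups*, J. Funct. Anal. 72 (1987).
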